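\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cQ{\mathcal Q}\def\cS{\mathcal S}\def\cW{\mathcal W}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\fc{\mathfrak c}\def\one{\mathbf 1}
\def\vf{\varphi}\def\ve{\varepsilon}
\def\Qf{\cQ_{\mathrm{fin}}}\def\Id{\mathrm{Id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Local limit theorem for arbitrarily deforming billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

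\begin{abstract}
We consider a planar periodic Lorentz gas whose scatterers are moved and deformed at every collision. The scatterers keep their perimeters and obey uniform bounds on curvature, smoothness and separation. We prove a mixing Local Limit Theorem for the cell index along \emph{every} sequence of such tables: the changes need not be small, slow or random, and the horizon may be finite or infinite. In finite horizon we obtain the optimal error $O(n^{-3/2})$ and expansions of all orders. In general, the normalization is governed by the corridors that open along the sequence. The main step is a proof of exponential loss of memory for arbitrary compositions of dispersing billiard maps.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The periodic Lorentz gas describes a point particle bouncing among periodically placed convex obstacles. Its ergodic theory goes back to Sinai \cite{Si}. When the horizon is finite, the cell index of the particle satisfies a Central Limit Theorem (CLT) \cite{BSC} and a Local Limit Theorem (LLT) \cite{SV1}, with expansions of all orders \cite{FP}. When the horizon is infinite, the normalization $\sqrt n$ becomes $\sqrt{n\log n}$ \cite{Bl,SV2,CD}; see \cite{PT} for error terms in the LLT and \cite{BBT} for a proof using anisotropic Banach spaces.

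Demers, P\`ene and Zhang \cite{DPZ} allowed the table to change at each collision. They proved a mixing LLT with error $O(n^{-3/2})$ when the tables are independent, identically distributed and close to one fixed table with finite horizon. Their result is annealed, that is, averaged over the tables. Quenched LLTs for random maps close to a fixed hyperbolic map are proved in \cite{DFGV,DrH} under an aperiodicity hypothesis. For deterministic sequences of expanding maps, the LLT and its obstructions are analysed in \cite{DH}.

Less is known for deterministic sequences of billiards. Stenlund, Young and Zhang \cite{SYZ} proved exponential loss of memory when the scatterers move slowly. Demers and Liverani \cite{DL1} proved it for \emph{admissible} sequences, which consist of long blocks of nearly equal tables. For admissible sequences they also obtained a CLT, provided that the variance grows fast enough \cite{DL2}; see the survey \cite{DL3}. In these works on billiards, mixing of the sequence is inherited from the mixing of one fixed map.

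The purpose of this article is to remove these restrictions. We keep the model of \cite{DPZ}, but allow any sequence of tables with uniform geometric bounds, with no condition on the horizon. We prove exponential loss of memory, at least linear growth of the covariance, and the mixing LLT, all uniformly in the sequence. Quenched LLTs follow, as does the annealed LLT of \cite{DPZ} without its smallness hypothesis.

We use the Nagaev--Guivarc'h method \cite{GH} on the Banach spaces of Demers and Zhang \cite{DZ1,DZ2}, and we rely on their Lasota--Yorke inequalities. The new ingredient replaces perturbation from a fixed map. If the twisted transfer operators fail to contract uniformly, then some limiting sequence of tables carries a nontrivial orbit of functions that is relatively compact in $L^2$. This reduction is in the spirit of Sacker and Sell \cite{SS}, and uses Favard's device of minimizing a norm \cite{Fa}. A quantitative Hopf argument shows that these functions have uniformly bounded variation. Their level curves then have bounded length at all times, which hyperbolicity forbids unless the functions are locally constant. This takes the place of Sinai's local ergodic theorem. For long flights we adapt ideas from \cite{Bl,SV2,CD,BBT}.

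Section \ref{nota} describes the model and Section \ref{results} states the results. Section \ref{ops} studies the transfer operators, and Section \ref{proofs} derives the limit theorems. Two geometric lemmas are proved in the appendices.

\section{Notation and assumptions}\label{nota}

\subsection{Billiard tables}
Fix lengths $l_1,\dots,l_I$ with sum $l$, and constants $\tau_*,\cK_*\in(0,1]$ and $E_*>0$. A \emph{table} $Q$ is a family of clockwise arclength parametrizations $\Gamma_i:\R/l_i\Z\to\R^2$ of the boundaries of compact convex sets $O_1,\dots,O_I$. Its \emph{scatterers} are the sets $O_i+\ell$, $\ell\in\Z^2$. Let $\cQ$ be the set of tables such that
\begin{itemize}
\item $|\Gamma_i|_{C^3}\le E_*$, and the curvature $\cK$ lies in $[\cK_*,\cK_*^{-1}]$;
\item distinct scatterers are at distance at least $\tau_*$.
\end{itemize}
All tables share the phase space and the probability measure
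\[
M=\bigsqcup_{i=1}^I(\R/l_i\Z)\times[-\tfrac\pi2,\tfrac\pi2],\qquad d\mu=\frac{\cos\vf}{2l}\,dr\,d\vf .
\]
We write $\mu(f)=\int f\,d\mu$, and $M^\circ$ for the interior of $M$. By periodicity, the ray issued from $x\in M^\circ$ meets a scatterer. The segment up to the first meeting is the \emph{flight} of $x$, and $\tau(x)$ is its length. We call $x$ and its flight \emph{regular} if this meeting is transversal. Regular points form an open set of full measure. On this set the billiard map $T_Q$ is a $\mu$-preserving diffeomorphism onto its image. The \emph{cell change} $\Phi_Q\in\Z^2$, equal to $\ell$ for a flight from $O_i$ to $O_j+\ell$, is locally constant there.

With $\iota(r,\vf)=(r,-\vf)$ we have $T_Q^{-1}=\iota\circ T_Q\circ\iota$ and $\Phi_Q\circ\iota\circ T_Q=-\Phi_Q$. In particular $\Phi_Q$ has a symmetric law.

A \emph{corridor} $\fc$ is a maximal open strip that meets no scatterer, considered up to lattice translations. It has a width $d_\fc$ and is parallel to a primitive vector $\xi_\fc\in\Z^2$. Set
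\begin{equation}\label{eq:D}
e_\fc=\frac{\xi_\fc}{|\xi_\fc|},\qquad w_\fc=\frac{|\xi_\fc|\,d_\fc^2}{l},\qquad D(Q)=\sum_\fc w_\fc\,e_\fc\otimes e_\fc .
\end{equation}
Let $\Qf$ be the set of tables without corridors. It contains all finite horizon tables of $\cQ$, and $\Phi_Q$ is uniformly bounded for $Q\in\Qf$ (Lemma \ref{lem:long}).

\subsection{Sequences of tables}
Let $\omega=(Q_k)_{k\ge0}\in\cQ^\N$. The $k$-th flight takes place in $Q_k$. As in \cite{DPZ}, the particle keeps its cell and its coordinates $(r,\vf)$ while the table changes. Write $T_k=T_{Q_k}$, $\Phi_k=\Phi_{Q_k}$, and
\[
T_{j,k}=T_{k-1}\circ\dots\circ T_j,\qquad Y_k=\Phi_k\circ T_{0,k},\qquad S_n=Y_0+\dots+Y_{n-1}.
\]
Thus $S_n$ is the cell index after $n$ collisions. For $u\in\R^2$ define
\[
\cL_{u,Q}h=(e^{iu\cdot\Phi_Q}h)\circ T_Q^{-1},\qquad \cL_{u,k}=\cL_{u,Q_k},\qquad \cL_u^{j,k}=\cL_{u,k-1}\cdots\cL_{u,j}.
\]
These operators are unitary on $L^2(\mu)$, and
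\begin{equation}\label{eq:fourier}
\cH_{\ell,n}h:=\cL_0^{0,n}(\one_{\{S_n=\ell\}}h)=\frac1{(2\pi)^2}\int_{[-\pi,\pi]^2}e^{-iu\cdot\ell}\cL_u^{0,n}h\,du .
\end{equation}

We fix a H\"older exponent $\alpha\in(0,1]$. Unless otherwise indicated, the constants $C,c>0$, $\theta,\kappa\in(0,1)$ and $n_0$, and those implied by $O(\cdot)$, depend only on $\cQ$, $\alpha$ and the parameters of the norms in Section \ref{sec:spaces}. They may change from line to line, but never depend on $\omega$.

\subsection{Uniform properties}
A tangent vector is \emph{increasing} if $dr\,d\vf\ge0$ and \emph{decreasing} if $dr\,d\vf\le0$. It is \emph{unstable} if $\cK_*\le d\vf/dr\le\cK_*^{-1}+\tau_*^{-1}$, and \emph{stable} if $-d\vf/dr$ lies in this interval. With the index $1$ referring to the next collision, we have \cite[Chapter 2]{CM}
\begin{equation}\label{eq:DT}
DT_Q=\frac{-1}{\cos\vf_1}\begin{pmatrix}\tau\cK+\cos\vf&\tau\\ \tau\cK\cK_1+\cK\cos\vf_1+\cK_1\cos\vf&\tau\cK_1+\cos\vf_1\end{pmatrix}.
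\end{equation}
So $DT_Q$ maps increasing vectors $v$ to unstable vectors, and $\cos\vf_1|dr_1|=(\tau\cK+\cos\vf)|dr|+\tau|d\vf|$. With $\Lambda=1+\tau_*\cK_*$ this gives
\begin{equation}\label{eq:hyp}
|DT_Qv|\ge c\,\tau|v|,\qquad \cos\vf(T_{0,n}x)\,|DT_{0,n}(x)v|\ge c\Lambda^n|v|\quad(n\ge1).
\end{equation}
The same holds for the inverse maps and decreasing vectors.

The lines $|\vf|=\pi/2-k^{-2}$, $k\ge k_0$, cut $M$ into a central region and \emph{homogeneity strips} $\mathbb H_{\pm k}$. Let $\cS$ be the union of these lines and $\partial M$. Let $\widehat\cW^s$ be the set of stable curves that do not cross $\cS$ and have curvature at most $B$, and let $\cW^s$ consist of those of length at most $\delta_0$. We write $J_WT$ for the Jacobian of $T$ along $W$.

By \cite[Theorem 2.7]{DZ2}, the maps $T_Q$, $Q\in\cQ$, satisfy hypotheses (H1)--(H5) of that paper with uniform constants, whether the horizon is finite or infinite. In particular, for suitable $k_0,B,\delta_0$ and some $\zeta<1$, the following hold.
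\begin{itemize}
\item[\bf(P1)] If $W\in\widehat\cW^s$, the components $V_i$ of $T_Q^{-1}W\setminus\cS$ belong to $\widehat\cW^s$. If $W\in\cW^s$, then $\sum_i|J_{V_i}T_Q|_\infty^\zeta\le C$.
\item[\bf(P2)] If $T_{0,j}W\in\widehat\cW^s$ for $0\le j\le n$, then $|\log J_WT_{0,n}(x)-\log J_WT_{0,n}(y)|\le Cd(x,y)^{1/3}$ for $x,y\in W$.
\end{itemize}

\section{Main results}\label{results}

In Section \ref{sec:spaces} we recall the Banach space $(\cB,\|\cdot\|)$ of \cite{DZ2,DPZ}. It contains $C^\alpha(M)$, and $h\mapsto\mu(gh)$ is continuous on it for $g\in C^\alpha(M)$. Let $\Pi h=\mu(h)\one$.

\subsection{Loss of memory}

\begin{theo}\label{th:mix}
For every $\omega\in\cQ^\N$ and $n\ge0$:
\begin{itemize}
\item[(a)] $\|\cL_0^{0,n}-\Pi\|_{L(\cB)}\le C\theta^n$. In particular,
\[
|\mu(f\cdot g\circ T_{0,n})-\mu(f)\mu(g)|\le C\theta^n|f|_{C^\alpha}|g|_{C^\alpha}.
\]
\item[(b)] If $\operatorname{dist}(u,2\pi\Z^2)\ge\beta>0$, then $\|\cL_u^{0,n}\|_{L(\cB)}\le C_\beta\theta_\beta^n$, where $C_\beta$ and $\theta_\beta<1$ do not depend on $\omega$ or $u$.
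\end{itemize}
\end{theo}

\subsection{Local Limit Theorem}
For a positive definite matrix $A$ let
\[
G_A(\ell)=\frac{\exp(-\frac12A^{-1}\ell\cdot\ell)}{2\pi\sqrt{\det A}}.
\]
The variables $Y_k$ may have infinite variance, but $Y_j\otimes Y_k$ is integrable for $j\ne k$ (Lemma \ref{lem:cov}). We therefore truncate only the diagonal terms of the covariance. Set
\[
A_n=n\,\Id+\log n\sum_{k<n}D(Q_k),\qquad E_n=\{y\in\R^2:A_n^{-1}y\cdot y\le1\},
\]
\[
\Sigma_n^2=\sum_{k<n}\mu\big(Y_k\otimes Y_k\,\one_{\{Y_k\in E_n\}}\big)+\sum_{j,k<n,\ j\ne k}\mu(Y_j\otimes Y_k).
\]
If $\omega\in\Qf^\N$ and $n\ge n_0$, then $\Sigma_n^2$ is simply the covariance matrix of $S_n$.

\begin{theo}[Finite horizon]\label{th:fin}
For every $\omega\in\Qf^\N$ and $n\ge n_0$ we have $cn\,\Id\le\Sigma_n^2\le Cn\,\Id$ and
\[
\sup_{\ell\in\Z^2}\big\|\cH_{\ell,n}-G_{\Sigma_n^2}(\ell)\Pi\big\|_{L(\cB)}\le Cn^{-3/2}.
\]
In particular, uniformly in $\ell$,
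\[
\mu\big(f\,\one_{\{S_n=\ell\}}\,g\circ T_{0,n}\big)=G_{\Sigma_n^2}(\ell)\mu(f)\mu(g)+O\big(n^{-3/2}|f|_{C^\alpha}|g|_{C^\alpha}\big).
\]
Moreover, there are polynomials $P_{j,n}$ on $\R^2$ of degree at most $3j$, with coefficients in $L(\cB)$ bounded uniformly in $n$ and $\omega$, such that for every $m\ge1$,
\[
\sup_{\ell\in\Z^2}\Big\|\cH_{\ell,n}-G_{\Sigma_n^2}(\ell)\Big(\Pi+\sum_{j=1}^mn^{-j/2}P_{j,n}(\ell/\sqrt n)\Big)\Big\|_{L(\cB)}\le C_mn^{-(m+3)/2}.
\]
\end{theo}

\begin{rem}
The exponent $3/2$ is optimal. Take a smooth $f$ with $\mu(f)=1$, supported in an open set of regular points on which $\Phi_0=e\ne0$. Then $\mu(f\one_{\{S_{n+1}=\ell\}})$ can also be computed from the shifted sequence, with density $\cL_{0,0}f$ and target $\ell-e$. The two covariance matrices differ by $O(1)$, so the two Gaussian approximations differ by at least $cn^{-3/2}$ for some $\ell$.
\end{rem}

\begin{theo}[Arbitrary horizon]\label{th:gen}
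For every $\omega\in\cQ^\N$ and $n\ge n_0$ we have
\[
cA_n\le\Sigma_n^2\le CA_n,\qquad \Sigma_n^2=\log n\sum_{k<n}D(Q_k)+O(n\log\log n),
\]
and, uniformly in $\ell\in\Z^2$,
\[
\mu\big(f\,\one_{\{S_n=\ell\}}\,g\circ T_{0,n}\big)=G_{\Sigma_n^2}(\ell)\mu(f)\mu(g)+O\left(\frac{|f|_{C^\alpha}|g|_{C^\alpha}}{\log n\,\sqrt{\det\Sigma_n^2}}\right).
\]
\end{theo}

Corridors may open, close and change direction at any time. Theorem \ref{th:gen} covers the diffusive regime, the superdiffusive regime and the intermediate ones, which may differ from one direction to another.

\subsection{Random tables}
Let $\mathbb P$ be a probability on $\cQ^\N$ that is invariant and ergodic for the shift $\sigma$. Put $\bar\mu=\mu\otimes\mathbb P$ and $\bar T(x,\omega)=(T_{Q_0}x,\sigma\omega)$. Fix $\varkappa>1$. Following \cite{DPZ}, let $\widetilde\cB$ be the space of measurable maps $\omega\mapsto f_\omega\in\cB$ that are bounded and Lipschitz for the distance $\varkappa^{-\min\{k:Q_k\ne Q'_k\}}$. Its norm is the supremum norm plus the Lipschitz constant.

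\begin{cor}\label{cor:random}
\begin{itemize}
\item[(a)] If $\mathbb P$ is carried by $\Qf^\N$, then $\Sigma_n^2/n$ converges almost surely to a constant positive definite matrix $\Sigma^2$. For almost every $\omega$ and all $f,g\in C^\alpha(M)$,
\[
\sup_\ell\big|\mu(f\,\one_{\{S_n=\ell\}}\,g\circ T_{0,n})-G_{n\Sigma^2}(\ell)\mu(f)\mu(g)\big|=o(1/n).
\]
If instead $\bar D=\int D(Q_0)\,d\mathbb P$ is invertible, the same estimate holds with $n\log n\,\bar D$ in place of $n\Sigma^2$ and with error $o(1/(n\log n))$.
\item[(b)] Let $\mathbb P=\eta^{\otimes\N}$, where $\eta$ is any probability on $\Qf$. If $f\in\widetilde\cB$ and $H_g=\bar\mu(g\,\cdot)\in\widetilde\cB'$, then, uniformly in $\ell$,
\[
\bar\mu\big(f\,\one_{\{S_n=\ell\}}\,g\circ\bar T^n\big)=G_{n\Sigma^2}(\ell)\bar\mu(f)\bar\mu(g)+O_\varkappa\big(n^{-3/2}\|f\|_{\widetilde\cB}\|H_g\|_{\widetilde\cB'}\big).
\]
\end{itemize}
\end{cor}

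Part (b) is \cite[Theorem 2.2]{DPZ}, for the families of tables of \cite[Section 1.5]{DPZ}, with no smallness assumption. As in that paper, the perimeters are fixed so that all maps preserve $\mu$. Our proof of Theorem \ref{th:mix} uses compactness and gives no explicit rate $\theta$.

\section{Transfer operators}\label{ops}

\subsection{The Banach space $\cB$}\label{sec:spaces}
Each $W\in\cW^s$ is the graph of a function $\vf_W$ over an interval $I_W$. For $W_1,W_2$ in the same homogeneity region let
\[
d(W_1,W_2)=|I_{W_1}\triangle I_{W_2}|+|\vf_{W_1}-\vf_{W_2}|_{C^1(I_{W_1}\cap I_{W_2})},
\]
and let $d(W_1,W_2)=\infty$ otherwise. Fix $0<q<p<\min(\frac13,\alpha)$, $0<\varsigma<1-\zeta$ and $0<\gamma<\min(\varsigma,p-q)$ with $\gamma/(1-\gamma)<\alpha$. Let $C^p(W)$ be the closure of the smooth functions in the $p$-H\"older norm. With integrals taken against arclength and $W,W_i\in\cW^s$, define
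\[
|h|_w=\sup_{W,\ |\psi|_{C^p(W)}\le1}\Big|\int_Wh\psi\Big|,\qquad
\|h\|_s=\sup_{W,\ |\psi|_{C^q(W)}\le1}|W|^{-\varsigma}\Big|\int_Wh\psi\Big|,
\]
\[
\|h\|_u=\sup\ \ve^{-\gamma}\Big|\int_{W_1}h\psi_1-\int_{W_2}h\psi_2\Big|.
\]
The last supremum is over $\ve\le\ve_0$, $d(W_1,W_2)\le\ve$, and $|\psi_i|_{C^p(W_i)}\le1$ with $\psi_1=\psi_2$ as functions of $r\in I_{W_1}\cap I_{W_2}$. Here $\ve_0$, and $c_0$ below, are small constants. The space $\cB$ is the completion of $C^1(M)$ for $\|h\|=\|h\|_s+c_0\|h\|_u$, and $|h|_w\le C\|h\|$. Put $\cB^0=\{h\in\cB:\mu(h)=0\}$.

\begin{prop}[\cite{DZ1,DZ2,DPZ}]\label{prop:LY}
\begin{itemize}
\item[(a)] $C^\alpha(M)$ embeds continuously in $\cB$, we have $|\mu(gh)|\le C|g|_{C^\alpha}|h|_w$, and the unit ball of $\cB$ is totally bounded for $|\cdot|_w$.
\item[(b)] The operators $\cL_{u,Q}$ act on $\cB$. For all $\omega\in\cQ^\N$, $u\in\R^2$ and $h\in\cB$,
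\begin{equation}\label{eq:LY}
|\cL_u^{0,n}h|_w\le C|h|_w,\qquad \|\cL_u^{0,n}h\|\le C\theta^n\|h\|+C|h|_w .
\end{equation}
\end{itemize}
\end{prop}

Part (a), and part (b) for $u=0$, are due to Demers and Zhang; compositions are treated in \cite[Section 5.3, Proposition 5.6]{DZ2}. The constants depend only on those in (H1)--(H5). The case $u\ne0$ is \cite[Lemma 3.14]{DPZ}. That lemma is stated for nearby tables with finite horizon, so we recall why neither assumption is needed.

For $f\in C^1(M)$ the norms of $\cL_u^{0,n}f$ are given by the formulas above. One writes
\[
\int_W\cL_u^{0,n}f\,\psi=\sum_ie^{iu\cdot S_n|_{W_i}}\int_{W_i}f\,\psi\circ T_{0,n}\,J_{W_i}T_{0,n},
\]
where the $W_i\in\cW^s$ are the pieces of $T_{0,n}^{-1}W$. The proof for $u=0$ bounds each term in absolute value, except in the estimate of $\|\cdot\|_u$, where it bounds differences over matched pairs of pieces. Two matched pieces are joined by curves that avoid the singularities of $T_{0,n}$, so $S_n$ has the same value on both. All the bounds are therefore unchanged.

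It remains to see that $\cL_{u,Q}f\in\cB$ when $\Phi_Q$ is unbounded. Let $\chi_m$ be the indicator of $\bigcup_{|k|>m}\mathbb H_k$. Flights that end outside these strips have bounded length, by Lemma \ref{lem:long}(b) and time reversal. Hence $(1-\chi_m)\cL_{u,Q}f$ is the product of $\cL_{0,Q}f$ and a function that is constant on the elements of a finite partition with increasing or horizontal boundaries. Such a product lies in $\cB$ by \cite[Lemma 3.3(b)]{DPZ}. Finally $\|\chi_m\cL_{u,Q}f\|\to0$, because stable curves in these strips have length $O(m^{-3})$ and $\|\cL_{u,Q}f\|_u$ is also finite for a slightly larger $\gamma$.

The next lemma relates $|\cdot|_w$ to weak convergence in $L^2$.

\begin{lem}\label{lem:interp}
For each $\delta>0$ there is a compact set $\mathcal E\subset L^2(\mu)$ such that every bounded Borel function $h$ satisfies
\[
|h|_w\le\delta\|h\|+\sup_{\Psi\in\mathcal E}|\mu(h\Psi)|.
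\]
\end{lem}

\begin{proof}
Let $W\in\cW^s$ and $|\psi|_{C^p(W)}\le1$, and fix a small $\rho$. A subcurve lying over an interval of length at most $3\rho$ contributes at most $C\rho^\varsigma\|h\|$ to $\int_Wh\psi$. So we may assume $|I_W|>3\rho$, and we remove an interval of length $\rho$ from each end of $I_W$.

The remaining curve, a graph over some $I'$, is at vertical distance at least $\cK_*\rho$ from $\cS$. Let $\ve<\min(\ve_0,\cK_*\rho/2)$. Translating this curve and $\psi$ vertically by $|t|\le\ve$ changes the integral by at most $C\ve^\gamma\|h\|$. The average over $t$ of the translated integrals is $\mu(h\Psi)$, where
\[
\Psi(r,\vf)=\frac{l\,\psi(r)\sqrt{1+\vf_W'(r)^2}}{\ve\cos\vf}\,\one_{\{r\in I',\ |\vf-\vf_W(r)|\le\ve\}} .
\]
For fixed $\rho$ and $\ve$, these functions form a relatively compact subset of $L^2(\mu)$ by the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Compact orbits are trivial}
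Let $\overline\cQ$ be the closure of $\cQ$ in the $C^2$ topology. It is compact. Its tables need not be $C^3$, but their billiard maps are $C^1$ at regular points, preserve $\mu$, and satisfy \eqref{eq:DT} and \eqref{eq:hyp}. A regular flight depends continuously on the table and on the initial point. Hence $\cL_{u,Q}$ and its inverse depend continuously on $(u,Q)\in\R^2\times\overline\cQ$ in the strong operator topology of $L^2(\mu)$.

The following quantitative form of the Hopf argument is proved in Appendix \ref{app:hopf}. We write $dy$ for Lebesgue measure on $M$.

\begin{lem}\label{lem:hopf}
Let $Q_{-n},\dots,Q_{n-1}\in\overline\cQ$ with $n\ge1$, let $u\in\R^2$, and let $F,G$ be Lipschitz functions on $M$ with $|F|,|G|\le1$. Put $a=(\cL_u^{0,n})^{-1}F$ and $b=\cL_u^{-n,0}G$. For $0<\ve\le c$,
\[
\frac1{\ve^2}\iint_{d(x,y)<\ve}|a(x)-b(y)|\,d\mu(x)\,dy\le C\Big(\ve+\|a-b\|_{L^1(\mu)}+\Lambda^{-n}(\Lip F+\Lip G)\Big).
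\]
\end{lem}

\begin{prop}\label{prop:rigid}
Let $(Q_k)\in\overline\cQ^{\,\Z}$ and $u\in\R^2$. Suppose that $|h_k|\le1$ and $h_{k+1}=\cL_{u,k}h_k$ for all $k\in\Z$, and that $\{h_k\}$ is relatively compact in $L^2(\mu)$. Then $h_0$ is constant, and it is zero if $u\notin2\pi\Z^2$.
\end{prop}

\begin{proof}
\emph{Step 1: bounded variation.} Given $\delta>0$, there is a finite set of Lipschitz functions bounded by $1$ that approximates every $h_k$ within $\delta$ in $L^1(\mu)$. Apply Lemma \ref{lem:hopf} at time $k$, with $F$ and $G$ from this set approximating $h_{k+n}$ and $h_{k-n}$. Both $a$ and $b$ are then within $\delta$ of $h_k$. Choosing $n$ large for each $\delta$ and letting $\delta\to0$, we obtain
\[
\iint_{d(x,y)<\ve}|h_k(x)-h_k(y)|\,d\mu(x)\,dy\le C\ve^3 .
\]
At distance more than $\ve$ from $\partial M$, the mollification of $h_k$ at scale $\ve$ has gradient at most $C\ve^{-3}\int_{d(x,y)<\ve}|h_k(x)-h_k(y)|\,dy$. Letting $\ve\to0$ shows that $h_k$ has locally bounded variation in $M^\circ$, and
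\begin{equation}\label{eq:BV}
\int_{M^\circ}\cos\vf\;d|Dh_k|\le C\qquad\text{for all }k\in\Z .
\end{equation}
Here $|Dh|=|D\re h|+|D\im h|$.

\emph{Step 2: the derivative vanishes.} Let $v$ be the real or imaginary part of $h_0$. Write $Dv=\nu|Dv|$ with $|\nu|=1$, and let $t=\nu^\perp$. We use two standard facts on planar functions of bounded variation \cite[Chapter 3]{AFP}.
\begin{itemize}
\item[(i)] If $v=v'\circ F$ for a $C^1$ diffeomorphism $F$, then $|Dv'|=F_*(|DF\,t|\,|Dv|)$.
\item[(ii)] On any $C^1$ curve, $t$ is tangent to the curve $|Dv|$-almost everywhere.
\end{itemize}

Let $\mathcal R_n$ be the open set of points whose first $n$ flights are regular. On each of its components $S_n$ is constant and $h_0=e^{-iu\cdot S_n}h_n\circ T_{0,n}$. Since $T_{0,n}$ is injective on $\mathcal R_n$, (i) and \eqref{eq:BV} give
\[
\int_{\mathcal R_n}\cos\vf(T_{0,n}x)\,|DT_{0,n}(x)\,t(x)|\;d|Dv|(x)\le C .
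\]
By \eqref{eq:hyp}, the set $\{x\in\mathcal R_n:t(x)\text{ is increasing}\}$ has $|Dv|$-measure at most $C\Lambda^{-n}$. So $|Dv|$ gives no mass to the points of $\mathcal R=\bigcap_n\mathcal R_n$ at which $t$ is increasing.

The points of $M^\circ$ whose ray is tangent to a given scatterer lie on $C^1$ curves of slope $-\cK-\cos\vf/\tau'<0$, where $\tau'$ is the distance to the tangency. Preimages of such curves also have negative slope. Hence $M^\circ\setminus\mathcal R$ is covered by countably many $C^1$ curves of negative slope. By (ii), $|Dv|$ gives no mass to the points of this set at which $t$ is increasing either.

The same argument with the inverse maps excludes the points at which $t$ is decreasing. Every vector is increasing or decreasing, so $Dv=0$. This applies at every time. Thus $h_k$ equals a constant $z_k(i)$ on the $i$-th component of $M$.

\emph{Step 3: the constants agree.} Set $H_k(O_i+\ell)=e^{-iu\cdot\ell}z_k(i)$. Join two scatterers of $Q_0$ by an edge if there is a regular flight between them. Such flights are reversible and form open sets. So the relation $h_1\circ T_0=e^{iu\cdot\Phi_0}h_0$ gives $H_1(O')=H_0(O)$ whenever $O$ and $O'$ are adjacent. Therefore $H_0$ has the same value at any two scatterers joined by a path of even length.

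The graph is connected: a generic segment between interior points of two scatterers passes through a chain of adjacent scatterers. It also contains a triangle (a tangency is used similarly in \cite{CL}). Indeed, choose a line of irrational slope that is tangent to exactly one scatterer $O$. Let $O'$ and $O''$ be the first scatterers it meets on the two sides of the tangency. Nearby parallel lines on one side join $O'$ to $O''$. Those on the other side join $O'$ to $O$ and $O$ to $O''$.

Hence any two scatterers are joined by a path of even length. So $e^{-iu\cdot\ell}z_0(i)$ does not depend on $i$ or $\ell$, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{th:mix}}
In case (a) let $U=\{0\}$ and $\cB'_U=\cB^0$. In case (b) let $U=\{u\in[-\pi,\pi]^2:|u|\ge\beta\}$ and $\cB'_U=\cB$. In both cases the subspace $\cB'_U$ is invariant under $\cL_{u,Q}$ for $u\in U$. We claim that for each $f\in C^1(M)\cap\cB'_U$,
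\begin{equation}\label{eq:claim}
\lim_{n\to\infty}\ \sup_{\omega\in\cQ^\N,\ u\in U}|\cL_u^{0,n}f|_w=0 .
\end{equation}

Suppose this fails for some $f$, with $|f|\le1$. Then there are $n_i\to\infty$, $\omega^i$ and $u^i$ along which $|\cL_{u^i}^{0,n_i}f|_w$ is bounded below. By \eqref{eq:LY}, the functions $\cL_{u^i}^{0,k}f$, $0\le k\le n_i$, have weak norm bounded below and strong norm bounded above. Lemma \ref{lem:interp} provides $\delta>0$ and a compact set $\mathcal E\subset L^2(\mu)$ such that all these functions satisfy
\[
[h]:=\sup_{\Psi\in\mathcal E}|\mu(h\Psi)|\ge\delta .
\]

Give the unit ball of $L^\infty(\mu)$ the weak topology of $L^2(\mu)$. It is compact and metrizable, and $[\,\cdot\,]$ is continuous on it. Let $\mathcal X$ be the set of triples $(u,(Q_k)_{k\in\Z},(h_k)_{k\in\Z})$ such that $u\in U$ and, for all $k$,
\[
Q_k\in\overline\cQ,\qquad |h_k|\le1,\qquad h_{k+1}=\cL_{u,k}h_k,\qquad [h_k]\ge\delta .
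\]
In case (a) we also require $\mu(h_k)=0$. The set $\mathcal X$ is shift invariant. It is compact in the product topology, because the adjoints of the operators $\cL_{u,Q}$ are strongly continuous in $(u,Q)$. It is nonempty: recentre the orbits above at time $\lfloor n_i/2\rfloor$ and extract a limit.

The lower semicontinuous function $\|h_0\|_{L^2}$ attains its minimum on $\mathcal X$. Take a minimizer. All its functions $h_k$ have the same $L^2$ norm. Any sequence of shifts of the minimizer has a subsequence converging in $\mathcal X$, and by minimality no norm is lost in the limit. So the corresponding functions converge strongly in $L^2$. Thus $\{h_k\}$ is relatively compact, and Proposition \ref{prop:rigid} gives $h_0=0$. This contradicts $[h_0]\ge\delta$ and proves \eqref{eq:claim}.

By Proposition \ref{prop:LY}(a), the unit ball of $\cB'_U$ has arbitrarily fine finite nets for $|\cdot|_w$ in $C^1(M)\cap\cB'_U$. So \eqref{eq:LY} and \eqref{eq:claim} give $|\cL_u^{0,n}h|_w\le\delta_n\|h\|$ on $\cB'_U$, with $\delta_n\to0$ independent of $\omega$ and $u$. Using \eqref{eq:LY} again,
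\[
\|\cL_u^{0,2n}h\|\le C\theta^n\|\cL_u^{0,n}h\|+C|\cL_u^{0,n}h|_w\le C(\theta^n+\delta_n)\|h\| .
\]
For a fixed large $n$ the right side is at most $\frac12\|h\|$. Iterating, and recalling that $\cL_{0,Q}\one=\one$, proves the theorem. \qed

\subsection{The operators $\cL_u^{0,n}$ for small $u$}
We first show that
\begin{equation}\label{eq:pert}
|(\cL_{u,Q}-\cL_{0,Q})h|_w\le C|u|^\kappa|h|_w .
\end{equation}
On a curve $V_i$ from (P1), $\Phi_Q$ is constant and $|\Phi_Q|\le C/|J_{V_i}T_Q|_\infty$ by \eqref{eq:hyp}. Each $V_i$ consists of boundedly many curves of $\cW^s$. So, by (P2), the left side of \eqref{eq:pert} is at most
\[
C|h|_w\sup_W\sum_i|u|^\kappa\big|\Phi_Q|_{V_i}\big|^\kappa|J_{V_i}T_Q|_\infty\le C|u|^\kappa|h|_w\sup_W\sum_i|J_{V_i}T_Q|_\infty^{1-\kappa}.
\]
With $\kappa=1-\zeta$, (P1) gives \eqref{eq:pert}.

For $Q\in\Qf$ more is true. The map $u\mapsto\cL_{u,Q}$ is a trigonometric polynomial of bounded degree, and is bounded for real $u$. It therefore extends to an entire function, and $\cL_{u,Q}-\cL_{0,Q}=O(|u|)$ in both operator norms for complex $|u|\le1$.

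For fixed $u$ define
\[
Z_n=Z_n(u)=\mu(e^{iu\cdot S_n}),\qquad a_k=\mu(e^{iu\cdot\Phi_k}),\qquad v_k=(\Id-\Pi)\cL_{u,k}\one .
\]
Let $N_k$ be the restriction of $(\Id-\Pi)\cL_{u,k}$ to $\cB^0$. Put
\[
N_{j,k}=N_{k-1}\cdots N_j,\qquad \rho_{j,k}=\mu(\cL_{u,k}N_{j+1,k}v_j)\quad(j<k).
\]

\begin{prop}\label{prop:small}
There is $\beta>0$ such that the following hold for $\omega\in\cQ^\N$ and real $|u|\le\beta$. The numbers $Z_n$ do not vanish, and $\lambda_k=Z_{k+1}/Z_k$ satisfies
\begin{equation}\label{eq:lambda}
\lambda_k=a_k+\sum_{j<k}\rho_{j,k}\frac{Z_j}{Z_k},\qquad \Big|\rho_{j,k}\frac{Z_j}{Z_k}\Big|\le C|u|^\kappa\theta^{k-j},\qquad|\lambda_k-1|\le C|u|^\kappa .
\end{equation}
Moreover, for $h\in\cB$,
\begin{equation}\label{eq:ampl}
\|\cL_u^{0,n}h\|\le C|Z_n|\,\|h\|,\qquad |\cL_u^{0,n}h-Z_n\Pi h|_w\le C|Z_n|(|u|^\kappa+\theta^n)\|h\| .
\end{equation}
If $\omega\in\Qf^\N$, the same holds for complex $|u|\le\beta$.
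\end{prop}

\begin{proof}
Let $g\in\cB^0$. By \eqref{eq:pert}, $|\mu(\cL_{u,k}g)|\le C|u|^\kappa\|g\|$. Hence
\[
\|N_{j,j+2m}g-\cL_u^{j,j+2m}g\|\le C_m|u|^\kappa\|g\|.
\]
As in \cite{KL}, we combine \eqref{eq:LY} with a telescoping sum in the weak norm. Together with Theorem \ref{th:mix}(a), this gives
\[
\|\cL_u^{j,j+2m}g\|\le C\theta^m\|g\|+C|\cL_u^{j,j+m}g|_w\le C(\theta^m+m|u|^\kappa)\|g\| .
\]
Choosing $m$ large and then $\beta$ small, we get $\|N_{j,j+2m}\|\le\frac12$. For complex $u$ and $\omega\in\Qf^\N$, this follows directly from Theorem \ref{th:mix}(a) and norm continuity. So we can fix $\theta<1$ with
\[
\|N_{j,k}\|\le C\theta^{2(k-j)},\qquad|\rho_{j,k}|\le C|u|^\kappa\theta^{2(k-j)} .
\]

Write $\cL_u^{0,k}h=z_k\one+g_k$ with $g_k\in\cB^0$. Then $g_{k+1}=N_kg_k+z_kv_k$ and $z_{k+1}=a_kz_k+\mu(\cL_{u,k}g_k)$. Therefore
\begin{align}
g_k&=N_{0,k}g_0+\sum_{j<k}z_jN_{j+1,k}v_j,\label{eq:g}\\
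z_{k+1}&=a_kz_k+\sum_{j<k}\rho_{j,k}z_j+\mu(\cL_{u,k}N_{0,k}g_0).\label{eq:z}
\end{align}
For $h=\one$ we have $z_k=Z_k$ and $g_0=0$. If $|\lambda_i|\ge\theta$ for all $i<k$, then \eqref{eq:z} gives \eqref{eq:lambda}. For small $\beta$ this implies $|\lambda_k|\ge\theta$, so \eqref{eq:lambda} holds by induction.

For general $h$ put $y_k=z_k/Z_k$ and $\Delta_k=|y_{k+1}-y_k|$. Divide \eqref{eq:z} by $Z_k$ and subtract $\lambda_ky_k$. This gives
\[
\lambda_k(y_{k+1}-y_k)=\sum_{j<k}\rho_{j,k}\frac{Z_j}{Z_k}(y_j-y_k)+O(|u|^\kappa\theta^k\|h\|),
\]
so that $\Delta_k\le C|u|^\kappa\big(\sum_{i<k}\theta^{k-i}\Delta_i+\theta^k\|h\|\big)$. Summing over $k<n$ and absorbing the first term, we get $|y_n-\mu(h)|\le C|u|^\kappa\|h\|$. The first bound in \eqref{eq:ampl} now follows from \eqref{eq:g}.

For the second bound, note that $|v_j|_w\le C|u|^\kappa$ and that the $N_k$ are uniformly bounded for $|\cdot|_w$. So, with $m=n-j$ and some $\kappa'>0$,
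\[
|N_{j+1,n}v_j|_w\le C\min(\theta^{2m},C^m|u|^\kappa)\le C\theta^{3m/2}|u|^{\kappa'} .
\]
Insert this in \eqref{eq:g}, use $|z_j/Z_n|\le C\theta^{-m}\|h\|$, and rename $\kappa'$ as $\kappa$.
\end{proof}

\section{Proofs of the limit theorems}\label{proofs}

\subsection{Long flights and covariances}
The following uniform description of long flights is proved in Appendix \ref{app:long}.

\begin{lem}\label{lem:long}
For $Q\in\cQ$, the number of corridors and the quantities $|\xi_\fc|$, $d_\fc$ are uniformly bounded. There is $t_0\ge1$, independent of $Q$, with the following properties.
\begin{itemize}
\item[(a)] There is a function $X:M\to\R^2$ with $|\Phi_Q-X|\le C$ such that, for every Borel $F\ge0$ with $F(0)=0$,
\[
\mu(F(X))=\sum_\fc w_\fc\int_{|t|\ge t_0}\frac{F(te_\fc)}{(d_\fc^2+t^2)^{3/2}}\,dt .
\]
In particular $\mu(|\Phi_Q|\ge m)\le Cm^{-2}$.
\item[(b)] For $m\ge t_0$, the set $\{\tau\ge m\}$ lies in $\{\cos\vf\le Cm^{-1/2}\}$, and within distance $C/m$ of a bounded number of straight stable segments.
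\end{itemize}
\end{lem}

Put $Y_k^R=Y_k\one_{\{|Y_k|\le R\}}$. By symmetry, $Y_k$ and $Y_k^R$ are centred. For a fixed table, the last estimate in the next lemma is due to Chernov and Dolgopyat \cite{CD}.

\begin{lem}\label{lem:cov}
For $j<k$ and $R\ge1$,
\[
\big\||Y_j||Y_k|\big\|_{L^{20/19}}\le C,\qquad|\mu(Y_j\otimes Y_k-Y_j^R\otimes Y_k^R)|\le CR^{-\kappa},\qquad|\mu(Y_j\otimes Y_k)|\le C\theta^{k-j}.
\]
\end{lem}

\begin{proof}
Let $m$ be large, and let $F_k$ be the set $\{\tau\ge m\}$ for the table $Q_k$. By Lemma \ref{lem:long}(b), $T_jF_j=\iota F_j$ lies within $C/m$ of boundedly many unstable segments. So there is a smooth $\chi\ge\one_{T_jF_j}$ with $|\chi|_w\le C/m$. The function $h=\cL_0^{j+1,k}\chi$ is nonnegative, and $|h|_w\le C/m$ by \eqref{eq:LY}.

The set $F_k$ is covered by boundedly many families of parallel stable segments, each family of width $C/m$. It meets only strips $\mathbb H_{\pm i}$ with $i\ge cm^{1/4}$, on which $\cos\vf\le Ci^{-2}$. Fubini's theorem gives
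\[
\mu(T_{0,j}^{-1}F_j\cap T_{0,k}^{-1}F_k)\le\mu(\one_{F_k}h)\le\frac Cm\sum_{i\ge cm^{1/4}}i^{-2}|h|_w\le Cm^{-9/4}.
\]
Hence $\min(|Y_j|,|Y_k|)$ is bounded in $L^s$ for every $s<9/4$. The maximum is bounded in $L^s$ for every $s<2$. Since $\frac49+\frac12<\frac{19}{20}$, H\"older's inequality gives the first estimate, and then the second.

By Theorem \ref{th:mix}(a), uniformly in $u,u'\in\R^2$,
\[
\mu(e^{iu\cdot Y_j}e^{iu'\cdot Y_k})=\mu(\cL_{u',k}\cL_0^{j+1,k}\cL_{u,j}\one)=\mu(e^{iu\cdot Y_j})\mu(e^{iu'\cdot Y_k})+O(\theta^{k-j}).
\]
By Fourier inversion, the events $\{Y_j=\ell\}$ and $\{Y_k=\ell'\}$ have covariance $O(\theta^{k-j})$. So $|\mu(Y_j^R\otimes Y_k^R)|\le CR^6\theta^{k-j}$. Taking $R=\theta^{-(k-j)/12}$ gives the third estimate.
\end{proof}

For a bounded set $E\subset\R^2$ let
\[
V_{j,k}(E)=\sum_{j\le i<k}\mu(Y_i\otimes Y_i\one_{\{Y_i\in E\}})+\sum_{j\le i,i'<k,\ i\ne i'}\mu(Y_i\otimes Y_{i'}).
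\]
This matrix increases with $E$, and $\Sigma_n^2=V_{0,n}(E_n)$. Let $B_R$ be the closed disc of radius $R$ about $0$.

\begin{lem}\label{lem:lower}
There is $R_0$ such that $V_{0,n}(B_{R_0})\ge cn\,\Id$ for all $\omega\in\cQ^\N$ and $n\ge n_0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:cov}, there is $C_0$ such that $|V_{i,k}(E)-V_{i,j}(E)-V_{j,k}(E)|\le C_0$ for all $i<j<k$ and all $E$. Let $t=(2C_0+2)^{-1/2}$. By Theorem \ref{th:mix}(b), there is $N$ such that $|Z_N(te)|\le\frac14$ for all $\omega$ and all unit vectors $e$. With $S_N^R=\sum_{k<N}Y_k^R$,
\[
\tfrac14\ge\re Z_N(te)\ge1-\tfrac{t^2}2\mu\big((e\cdot S_N^R)^2\big)-CNR^{-2}.
\]
For large $R$ this gives $\mu((e\cdot S_N^R)^2)\ge2C_0+2$. By Lemma \ref{lem:cov}, for a large $R_0$ we get $V_{0,N}(B_{R_0})\ge(2C_0+1)\Id$. The same holds on every block of length $N$. Adding up the blocks gives $V_{0,n}(B_{R_0})\ge((C_0+1)\lfloor n/N\rfloor-CN)\Id$.
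\end{proof}

\subsection{Finite horizon: proof of Theorem \ref{th:fin}}
The bounds on $\Sigma_n^2$ follow from Lemmas \ref{lem:cov} and \ref{lem:lower}. By Proposition \ref{prop:small}, the functions $\log Z_n=\sum_{k<n}\log\lambda_k$ and $\cL_u^{0,n}/Z_n(u)$ are holomorphic on the complex ball $|u|<\beta$. They are bounded there by $Cn$ and $C$ respectively. Since $S_n$ is centred, Cauchy's estimates give
\[
\log Z_n(u)=-\tfrac12\Sigma_n^2u\cdot u+O(n|u|^3).
\]
After decreasing $\beta$, we get $\|\cL_u^{0,n}\|\le Ce^{-cn|u|^2}$ for real $|u|\le\beta$. By Theorem \ref{th:mix}(b), this extends to $u\in[-\pi,\pi]^2$. So the region $|u|>n^{-5/12}$ contributes $O(e^{-cn^{1/6}})$ to \eqref{eq:fourier}.

In the remaining region put $u=v/\sqrt n$, so that $|v|\le n^{1/12}$. Consider
\[
\Psi_v(s)=\exp\Big(\frac{\log Z_n(sv)+\frac12s^2\Sigma_n^2v\cdot v}{ns^2}\Big)\,\frac{\cL_{sv}^{0,n}}{Z_n(sv)} .
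\]
This function is holomorphic and uniformly bounded on the disc $|s|\le c(1+|v|)^{-3}$. Its Taylor coefficients $p_j(v)$ at $s=0$ are polynomials in $v$ of degree at most $3j$, with uniformly bounded coefficients in $L(\cB)$. Also $p_0=\cL_0^{0,n}=\Pi+O(\theta^n)$. Evaluating at $s=n^{-1/2}$ gives, for $n$ large,
\[
\cL_{v/\sqrt n}^{0,n}=e^{-\frac1{2n}\Sigma_n^2v\cdot v}\Big(\sum_{j=0}^mn^{-j/2}p_j(v)+O_m\big(n^{-(m+1)/2}(1+|v|)^{3m+3}\big)\Big).
\]
Insert this in \eqref{eq:fourier}, with $du=dv/n$, and extend the integral of the main terms to $\R^2$. The term containing $p_j$ becomes $n^{-j/2}G_{\Sigma_n^2}(\ell)$ times a polynomial in $\ell/\sqrt n$ of degree at most $3j$. Its coefficients are bounded because $c\,\Id\le\Sigma_n^2/n\le C\,\Id$. The error is $O_m(n^{-(m+3)/2})$. The case $m=0$ is the first assertion. \qed

\subsection{Arbitrary horizon: proof of Theorem \ref{th:gen}}
Analyticity is no longer available, so we expand $\lambda_k$ directly. For real $u$ let
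\[
F_E(y)=1-\cos(u\cdot y)-\tfrac12(u\cdot y)^2\one_E(y).
\]

\begin{lem}\label{lem:logZ}
For real $|u|\le\beta$, with $\beta$ small enough, and for every bounded set $E$,
\[
\log Z_n(u)=-\tfrac12V_{0,n}(E)u\cdot u-\sum_{k<n}\mu(F_E(Y_k))+O(n|u|^{2+\kappa}).
\]
The error term does not depend on $E$.
\end{lem}

\begin{proof}
Let $u\neq0$ and $J=\lceil C_1\log(1/|u|)\rceil$. We choose $C_1$ so large that the terms with $k-j>J$ contribute $O(|u|^3)$, both to the sum in \eqref{eq:lambda} and to $\sum_j\mu((u\cdot Y_j)(u\cdot Y_k))$.

Put $U_k=e^{iu\cdot Y_k}-1$ and $Y_{j,k}=Y_j+\dots+Y_{k-1}$. For $g\in\cB^0$ we have $\mu(\cL_{u,k}g)=\mu((e^{iu\cdot\Phi_k}-1)g)$. Moreover,
\[
N_{j+1,k}v_j=\cL_u^{j+1,k}v_j-\sum_{j<i<k}\rho_{j,i}\cL_u^{i+1,k}\one,\qquad v_j=\cL_{0,j}(e^{iu\cdot\Phi_j}-1)-(a_j-1)\one .
\]
It follows that
\[
\rho_{j,k}=\mu(U_jU_ke^{iu\cdot Y_{j+1,k}})-(a_j-1)\mu(U_ke^{iu\cdot Y_{j+1,k}})-\sum_{j<i<k}\rho_{j,i}\,\mu(U_ke^{iu\cdot Y_{i+1,k}}).
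\]
Here $\mu(|U_k|)\le C|u|$, and $\mu(|U_jU_k|)\le C|u|^2$ by Lemma \ref{lem:cov}. By symmetry, $1-a_j=\mu(1-\cos(u\cdot Y_j))=O(|u|^{3/2})$. Since $J|u|$ is small, induction on $k$ gives $|\rho_{j,k}|\le C|u|^2$ for $k-j\le J$. So the last two terms in the formula are $O(|u|^{5/2})$. For the first term,
\[
\big|U_jU_ke^{iu\cdot Y_{j+1,k}}+(u\cdot Y_j)(u\cdot Y_k)\big|\le C|u|^2|Y_j||Y_k|\min\Big(1,|u|\sum_{i=j}^k|Y_i|\Big).
\]
By Lemma \ref{lem:cov} and H\"older's inequality, the right side has integral $O(|u|^2(J|u|)^{1/20})$.

Finally, $Z_j/Z_k=1+O(J|u|^\kappa)$ for $k-j\le J$. After decreasing $\kappa$, \eqref{eq:lambda} becomes
\[
\lambda_k=1-\mu(1-\cos(u\cdot Y_k))-\sum_{j<k}\mu\big((u\cdot Y_j)(u\cdot Y_k)\big)+O(|u|^{2+\kappa}).
\]
In particular $\lambda_k-1=O(|u|^{3/2})$, so $\log\lambda_k=\lambda_k-1+O(|u|^3)$. Summing over $k$ proves the lemma.
\end{proof}

Take first $E=B_{R_0}$. Then $F_E\ge-C|u|^4$. By Lemmas \ref{lem:lower} and \ref{lem:logZ}, after decreasing $\beta$,
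\begin{equation}\label{eq:gauss}
|Z_n(u)|\le e^{-cn|u|^2}\qquad(|u|\le\beta,\ n\ge n_0).
\end{equation}

Next take $E=E_n$, and write $F=F_{E_n}$. Fix $k<n$, and let $X$ be given by Lemma \ref{lem:long} for $Q_k$. For a corridor $\fc$ of $Q_k$ let $R_\fc=(A_n^{-1}e_\fc\cdot e_\fc)^{-1/2}$. Then $te_\fc\in E_n$ exactly when $|t|\le R_\fc$, and $n\le R_\fc^2\le Cn\log n$.

We want to replace $\Phi_k$ by $X$. If exactly one of the two lies in $E_n$, then $X=te_\fc$ with $\big||t|/R_\fc-1\big|\le Cn^{-1/2}$. For each $\fc$ this event has measure at most $CR_\fc^{-2}n^{-1/2}$, and on it $|\Phi_k|,|X|\le CR_\fc$. Since also $\mu(|X|)\le C$, we obtain
\[
\mu(\Phi_k\otimes\Phi_k\one_{\{\Phi_k\in E_n\}})=\mu(X\otimes X\one_{\{X\in E_n\}})+O(1)=\sum_\fc w_\fc\log(R_\fc^2)\,e_\fc\otimes e_\fc+O(1).
\]
With Lemma \ref{lem:cov}, this gives the asymptotic formula for $\Sigma_n^2$, the bound $\Sigma_n^2\le CA_n$, and $\Sigma_n^2\ge A_n-Cn\,\Id$. Lemma \ref{lem:lower} gives $\Sigma_n^2\ge cn\,\Id$. Hence $\Sigma_n^2\ge cA_n$.

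If $\Phi_k$ and $X$ both lie in $E_n$, the inequality $|\sin s-s|\le C|s|^{3/2}$ gives
\[
|F(\Phi_k)-F(X)|\le C|u|^{5/2}(1+|X|)^{3/2}.
\]
If both lie outside $E_n$, then $|X|\ge\sqrt n$ and the difference is at most $C|u|^2|X|$. Including the exceptional event above, we get
\[
\mu(F(\Phi_k))=\mu(F(X))+O(|u|^{5/2}+n^{-1/2}|u|^2).
\]
With $a=|u\cdot e_\fc|$, the corridor $\fc$ contributes to $|\mu(F(X))|$ at most
\[
Cw_\fc\left(\int_0^{R_\fc}\min(a^2t^2,a^4t^4)\frac{dt}{t^3}+\int_{R_\fc}^\infty\min(1,a^2t^2)\frac{dt}{t^3}\right)\le Cw_\fc\,a^2\big(1+|\log(aR_\fc)|\big).
\]

Put $\mathfrak q=A_nu\cdot u$. The Cauchy--Schwarz inequality gives $aR_\fc\le\sqrt{\mathfrak q}$. So the last expression is at most $Cw_\fc R_\fc^{-2}(1+\mathfrak q)\log(2+\mathfrak q)$. Moreover, summing over the corridors of all the tables $Q_k$,
\[
\sum_{k<n}\sum_\fc\frac{w_\fc}{R_\fc^2}=\tr\Big(A_n^{-1}\sum_{k<n}D(Q_k)\Big)\le\frac2{\log n}.
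\]
Since $n|u|^2\le\mathfrak q$, Lemma \ref{lem:logZ} now yields, for $\mathfrak q\le(\log n)^3$,
\[
\log Z_n(u)=-\tfrac12\Sigma_n^2u\cdot u+O\Big(\frac{(1+\mathfrak q)\log(2+\mathfrak q)}{\log n}\Big).
\]
In this range the error is $o(1+\mathfrak q)$, while $\Sigma_n^2u\cdot u\ge c\,\mathfrak q$. Let $|f|_{C^\alpha},|g|_{C^\alpha}\le1$. Using \eqref{eq:ampl}, we conclude that
\begin{equation}\label{eq:central}
\big|\mu(g\,\cL_u^{0,n}f)-e^{-\frac12\Sigma_n^2u\cdot u}\mu(f)\mu(g)\big|\le\frac{C(1+\mathfrak q)^2e^{-c\mathfrak q}}{\log n}.
\end{equation}

If instead $\mathfrak q>(\log n)^3$ and $u\in[-\pi,\pi]^2$, then $n|u|^2\ge c(\log n)^2$. By \eqref{eq:gauss}, \eqref{eq:ampl} and Theorem \ref{th:mix}(b), $|\mu(g\,\cL_u^{0,n}f)|\le Ce^{-c(\log n)^2}$. This is negligible, and so is the integral of the Gaussian over $\{\mathfrak q>(\log n)^3\}$. The right side of \eqref{eq:central} has integral at most $C/(\log n\sqrt{\det A_n})$. The theorem follows from \eqref{eq:fourier}. \qed

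\subsection{Random tables: proof of Corollary \ref{cor:random}}
For $\omega\in\Qf^\N$ let
\[
\Theta(\omega)=\mu(Y_0\otimes Y_0)+\sum_{k\ge1}\mu(Y_0\otimes Y_k+Y_k\otimes Y_0).
\]
By Lemma \ref{lem:cov}, $\Theta$ is bounded and $\Sigma_n^2=\sum_{k<n}\Theta(\sigma^k\omega)+O(1)$. Birkhoff's theorem gives $\Sigma_n^2/n\to\Sigma^2=\int\Theta\,d\mathbb P$, and $\Sigma^2\ge c\,\Id$ by Theorem \ref{th:fin}. In the general case it gives $\Sigma_n^2/(n\log n)\to\bar D$. Part (a) now follows from Theorems \ref{th:fin} and \ref{th:gen}.

For (b), note that $\mu(Y_j\otimes Y_k)$ depends only on $Q_j,\dots,Q_k$. By Lemma \ref{lem:cov}, changing one table changes $\Sigma_n^2$ by $O(1)$. The Efron--Stein inequality gives $\int|\Sigma_n^2-n\Sigma^2|\,d\mathbb P\le C\sqrt n$. On the set $cn\,\Id\le A\le Cn\,\Id$, the derivative of $A\mapsto G_A(\ell)$ is $O(n^{-2})$ uniformly in $\ell$. So Theorem \ref{th:fin} implies
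\[
\int\|\cH_{\ell,n}-G_{n\Sigma^2}(\ell)\Pi\|_{L(\cB)}\,d\mathbb P\le Cn^{-3/2}.
\]

The quantity to be estimated is $H_g(F)$, where
\[
F_{\omega'}=\int\cH_{\ell,n}f_{(Q_0,\dots,Q_{n-1},\omega')}\,d\eta(Q_0)\cdots d\eta(Q_{n-1}).
\]
The Lipschitz constant of $F$ is $O(\varkappa^{-n}\|f\|_{\widetilde\cB})$. The integral of $\mu(f_{(Q_0,\dots,Q_{n-1},\omega')})$ over the first $n$ tables differs from $\bar\mu(f)$ by a quantity of the same order. Hence
\[
\|F-G_{n\Sigma^2}(\ell)\bar\mu(f)\one\|_{\widetilde\cB}\le C_\varkappa n^{-3/2}\|f\|_{\widetilde\cB}.
\]
Applying $H_g$ proves (b). \qed

\appendix

\section{Proof of Lemma \ref{lem:hopf}}\label{app:hopf}

Both sides of the inequality are continuous in the tables, so we may assume that these belong to $\cQ$.

\emph{Two foliations.} Let $\Omega^s$ be the open set of points $x$ whose first $n$ flights are regular and which satisfy $T_{0,j}x\notin\cS$ for $0\le j\le n$. On it consider the closed form $\nu^s=T_{0,n}^*(dr+d\vf)$. Let $W^s(x)$ be the maximal curve through $x$ in $\Omega^s$ on which $\nu^s$ vanishes. Its image under $T_{0,n}$ is a segment of slope $-1$. By (P1), $T_{0,j}W^s(x)\in\widehat\cW^s$ for $0\le j\le n$. By \eqref{eq:hyp}, $T_{0,j}$ multiplies lengths on $W^s(x)$ by at most $C\Lambda^{-j}$. Since $S_n$ is constant on $W^s(x)$, the function $a$ varies on it by at most $C\Lambda^{-n}\Lip F$.

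Invariance of $\mu$ gives $|\det DT_{0,n}(x)|=\cos\vf(x)/\cos\vf(T_{0,n}x)$. Therefore
\[
|\nu^s(x)|=\frac{\sqrt2\,\cos\vf(x)}{\cos\vf(T_{0,n}x)\,J_{W^s(x)}T_{0,n}(x)} .
\]
By (P2) and homogeneity, both $|\nu^s|$ and $\cos\vf$ are constant on each leaf up to a uniformly bounded factor.

Reversing time, define $\nu^u=(T_{-n,0}^{-1})^*(dr-d\vf)$ and its leaves $W^u(x)$. They have the corresponding properties, with $b$ and $G$ in place of $a$ and $F$.

\emph{Short leaves are rare.} Fix $C_2$ such that a stable curve and an unstable curve must cross if they pass through points at distance less than $\ve$ and extend by $C_2\ve$ on both sides of these points. Call $x$ \emph{good} if $W^s(x)$ and $W^u(x)$ exist and extend by $C_2\ve$ on both sides of $x$. We claim that the points that are not good have measure $O(\ve)$.

Suppose that $W^s(x)$ ends within arclength $C_2\ve$ of $x$. As we approach the endpoint, either the image at some time $j\le n$ tends to $\cS$, or the flight at some time $j<n$ tends to a segment touching a third scatterer. Otherwise the endpoint would lie in $\Omega^s$. Put $\delta_j=C\Lambda^{-j}\ve$. In the first case $T_{0,j}x$ is within $\delta_j$ of $\cS$. In the second, the flight of $T_{0,j}x$ passes within $\delta_j$ of a scatterer other than the two it joins.

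The $\delta$-neighbourhood of $\cS$ has measure at most
\[
C\delta^2+C\sum_{k\le\delta^{-1/2}}\delta(k^{-2}+\delta)\le C\delta .
\]
For the second case, recall that in the coordinates of oriented lines, $\mu$ is $(2l)^{-1}$ times the invariant measure on lines. Let $\delta<\tau_*/2$. A flight passing within $\delta$ of a third scatterer lies on a line that misses this scatterer by at most $\delta$. The line and the scatterer determine the flight. For each $O_i$ such lines have measure $4\pi\delta$, so these flights have measure $O(\delta)$. Summing over $j$, and arguing in the same way for $W^u$, proves the claim.

Since $\cos\vf(x)\le\cos\vf(y)+\ve$ when $d(x,y)<\ve$, the pairs in which $x$ or $y$ is not good contribute $O(\ve)$ to the left side of the lemma.

\emph{Exchanging the corners.} For good $x,y$ with $d(x,y)<\ve$, let $z$ be the local intersection point of $W^s(x)$ and $W^u(y)$. Let $z'$ be that of $W^u(x)$ and $W^s(y)$. Then $d(z,z')\le2C_2\ve$. The map $(x,y)\mapsto(z,z')$ is injective, since $x$ and $y$ are recovered from $z$ and $z'$ by the same construction.

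Use as local coordinates primitives of $\nu^s$ and $\nu^u$, continued along the four sides of the quadrilateral. In these coordinates the map is a permutation of the four variables. It therefore preserves the measure $|\nu^s\wedge\nu^u|\otimes|\nu^s\wedge\nu^u|$. By transversality, the density of $|\nu^s\wedge\nu^u|$ is comparable to $|\nu^s||\nu^u|$. Up to bounded factors, $|\nu^s|$ agrees at $x$ and $z$, and at $y$ and $z'$. Likewise $|\nu^u|$ agrees at $y$ and $z$, and at $x$ and $z'$. So the Lebesgue Jacobian of the map is bounded above and below. Also $\cos\vf(x)\le C\cos\vf(z)$. Hence
\[
\iint_{\text{good pairs}}|a-b|(z)\,d\mu(x)\,dy\le C\iint_{d(z,z')\le2C_2\ve}|a-b|(z)\,d\mu(z)\,dz'\le C\ve^2\|a-b\|_{L^1(\mu)} .
\]
The lemma follows, because
\[
|a(x)-b(y)|\le|a-b|(z)+C\Lambda^{-n}(\Lip F+\Lip G).\qed
\]

\section{Proof of Lemma \ref{lem:long}}\label{app:long}

The curvature bounds imply that each scatterer has width at least $2\cK_*$ in every direction, and diameter at most $2/\cK_*$. The lattice lines parallel to a primitive vector $\xi$ are $1/|\xi|$ apart. So a corridor satisfies $d_\fc+2\cK_*\le1/|\xi_\fc|$, and there are at most $I$ corridors in each direction. This proves the first assertion.

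\emph{Long flights cross corridors.} Consider a flight. By Dirichlet's approximation theorem, there is a primitive vector $\xi$ with $|\xi|\le C$ whose line makes an angle $\vartheta\in[0,\pi/2)$ with the flight such that
\begin{equation}\label{eq:angle}
(|\xi|+2/\cK_*)\tan\vartheta<2\cK_* .
\end{equation}
Call \emph{height} the coordinate orthogonal to $\xi$. The \emph{shadow} of a scatterer is the open strip parallel to $\xi$ between its lowest and highest points.

The chord joining these two points, together with its translates by $\Z\xi$, cuts the shadow into parallelograms. The flight cannot cross these chords. So inside a shadow it advances by at most $|\xi|+2/\cK_*$ along $\xi$. By \eqref{eq:angle}, it cannot traverse the shadow. Thus, apart from an initial and a final piece of length at most some $C_3$, the flight avoids all shadows.

Suppose $\tau>2C_3$. Then $\vartheta\ne0$, since a flight parallel to $\xi$ would stay in the shadow of its initial scatterer. The middle piece lies in a corridor $\fc$ parallel to $\xi$. The endpoints of the flight are outside $\fc$, so the flight crosses $\fc$ completely. Its part outside $\fc$ has length at most $2C_3$.

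\emph{Proof of (a).} Let $te_\fc$ be the displacement along $\fc$ during a complete crossing, so that $|t|=d_\fc\cot\vartheta$. If $t_0$ is large and $|t|\ge t_0$, then \eqref{eq:angle} holds with $\xi=\xi_\fc$. The preceding discussion then shows that the flight has only one such crossing. Put $X=te_\fc$ in this case, and $X=0$ for all other flights. The other flights have bounded length, so $|\Phi_Q-X|\le C$.

The flights crossing $\fc$ correspond, modulo translations, to the oriented lines through one period of its central line. For each direction of travel, these have measure $(2l)^{-1}|\xi_\fc|\sin\vartheta\,d\vartheta$. The substitution $|t|=d_\fc\cot\vartheta$ turns $\sin\vartheta\,d\vartheta$ into $d_\fc^2(d_\fc^2+t^2)^{-3/2}dt$. Each value of $t$ arises from two directions, one for each way of crossing. With \eqref{eq:D}, this gives the stated formula.

\emph{Proof of (b).} If $\tau\ge m\ge t_0$, then $(m-2C_3)\sin\vartheta\le d_\fc\le1$, so $\vartheta\le C/m$. The starting point is within height $C_3\sin\vartheta$ of the corridor. It is therefore within height $C/m$ of the highest or lowest point $r_*$ of its scatterer. The lower bound on the curvature gives $|r-r_*|\le Cm^{-1/2}$.

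At $r_*$ the tangent is parallel to $\xi$. Since the direction of the flight is within $C/m$ of $\pm\xi$,
\[
\vf+\int_{r_*}^r\cK=\pm\frac\pi2+O(1/m).
\]
As $\cK$ is uniformly Lipschitz, $\vf=\pm\frac\pi2-\cK(r_*)(r-r_*)+O(1/m)$. This gives $\cos\vf\le Cm^{-1/2}$, and places the point within $C/m$ of a segment of slope $-\cK(r_*)$, which is stable. There are boundedly many choices of $r_*$ and of the sign. \qed

\begin{thebibliography}{DFGV}

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem[BBT]{BBT} P. B\'alint, H. Bruin, D. Terhesiu, \emph{Periodic Lorentz gas with small scatterers}, arXiv:2107.10529.

\bibitem[Bl]{Bl} P. Bleher, \emph{Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon}, J. Stat. Phys. 66 (1992).

\bibitem[BSC]{BSC} L. Bunimovich, Ya. Sinai, N. Chernov, \emph{Statistical properties of two-dimensional hyperbolic billiards}, Russian Math. Surveys 46 (1991).

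\bibitem[CL]{CL} G. Canestrari, M. Lenci, \emph{K-mixing for aperiodic Lorentz gases}, arXiv:2607.24498.

\bibitem[CD]{CD} N. Chernov, D. Dolgopyat, \emph{Anomalous current in periodic Lorentz gases with infinite horizon}, Russian Math. Surveys 64 (2009).

\bibitem[CM]{CM} N. Chernov, R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.

\bibitem[DL1]{DL1} M. Demers, C. Liverani, \emph{Projective cones for sequential dispersing billiards}, Comm. Math. Phys. 401 (2023).

\bibitem[DL2]{DL2} M. Demers, C. Liverani, \emph{Central limit theorem for sequential dynamical systems}, arXiv:2502.07765.

\bibitem[DL3]{DL3} M. Demers, C. Liverani, \emph{Recent progress in the application of transfer operators to dispersing billiards}, arXiv:2606.10155.

\bibitem[DPZ]{DPZ} M. Demers, F. P\`ene, H.-K. Zhang, \emph{Local limit theorem for randomly deforming billiards}, Comm. Math. Phys. 375 (2020). Numbering refers to the arXiv version of February 2019.

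\bibitem[DZ1]{DZ1} M. Demers, H.-K. Zhang, \emph{Spectral analysis of the transfer operator for the Lorentz gas}, J. Mod. Dyn. 5 (2011).

\bibitem[DZ2]{DZ2} M. Demers, H.-K. Zhang, \emph{A functional analytic approach to perturbations of the Lorentz gas}, Comm. Math. Phys. 324 (2013). Numbering as cited in \cite{DPZ}.

\bibitem[DH]{DH} D. Dolgopyat, Y. Hafouta, \emph{Local limit theorems for expanding maps}, arXiv:2407.08690.

\bibitem[DFGV]{DFGV} D. Dragi\v cevi\'c, G. Froyland, C. Gonz\'alez-Tokman, S. Vaienti, \emph{A spectral approach for quenched limit theorems for random hyperbolic dynamical systems}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[DrH]{DrH} D. Dragi\v cevi\'c, Y. Hafouta, \emph{Limit theorems for random expanding or hyperbolic dynamical systems and vector-valued observables}, arXiv:2003.03631.

\bibitem[Fa]{Fa} J. Favard, \emph{Sur les \'equations diff\'erentielles lin\'eaires \`a coefficients presque-p\'eriodiques}, Acta Math. 51 (1928).

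\bibitem[FP]{FP} K. Fernando, F. P\`ene, \emph{Expansions in the local and the central limit theorems for dynamical systems}, arXiv:2008.08726.

\bibitem[GH]{GH} Y. Guivarc'h, J. Hardy, \emph{Th\'eor\`emes limites pour une classe de cha\^\i nes de Markov et applications aux diff\'eomorphismes d'Anosov}, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).

\bibitem[KL]{KL} G. Keller, C. Liverani, \emph{Stability of the spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa 28 (1999).

\bibitem[PT]{PT} F. P\`ene, D. Terhesiu, \emph{Sharp error term in local limit theorems and mixing for Lorentz gases with infinite horizon}, arXiv:2001.02270.

\bibitem[SS]{SS} R. Sacker, G. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations 15 (1974).

\bibitem[Si]{Si} Ya. Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys 25 (1970).

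\bibitem[SYZ]{SYZ} M. Stenlund, L.-S. Young, H.-K. Zhang, \emph{Dispersing billiards with moving scatterers}, Comm. Math. Phys. 322 (2013).

\bibitem[SV1]{SV1} D. Sz\'asz, T. Varj\'u, \emph{Local limit theorem for the Lorentz process and its recurrence in the plane}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[SV2]{SV2} D. Sz\'asz, T. Varj\'u, \emph{Limit laws and recurrence for the planar Lorentz process with infinite horizon}, J. Stat. Phys. 129 (2007).

\end{thebibliography}

\end{document}
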